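\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{A $\sqrt2$-Approximation for Nash Social Welfare under\\ Separable, Piecewise-Linear Concave Utilities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Anari, Mai, Oveis Gharan and Vazirani gave a factor 2 algorithm for maximizing the Nash social welfare (NSW) of indivisible items under separable, piecewise-linear concave (SPLC) utilities. The factor was later lowered to $e^{1/e}\approx 1.445$, and for additive utilities Viswanathan recently lowered it by a further, very small constant. We give a deterministic polynomial time algorithm with factor $\sqrt2\approx1.414$ for all SPLC utilities. It strengthens the configuration LP with Horn's eigenvalue inequalities, turns the solution into a market, and perturbs the agents' spending before rounding.
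\end{abstract}

\section{Introduction}

The Nash social welfare of an allocation is the geometric mean of the agents' utilities. For indivisible items and additive utilities, the first constant factor approximation is due to Cole and Gkatzelis \cite{CG}, who rounded a spending-restricted market equilibrium. Their algorithm was later shown to achieve factor 2 \cite{C+}. Anari, Mai, Oveis Gharan and Vazirani \cite{AMOV} obtained the same factor for SPLC utilities, where items come in several copies and further copies have decreasing marginal value.

Barman, Krishnamurthy and Vaish \cite{BKV} improved the additive case to $e^{1/e}+\epsilon$, and Chaudhury et al.\ \cite{CCG} extended this to SPLC utilities. Feng and Li \cite{FL} reached the same factor, even for weighted agents, by applying Shmoys--Tardos rounding \cite{ST} to a configuration LP. The number $e^{1/e}$ is a real obstacle. It is the integrality gap of the spending-restricted relaxation \cite{C+,FHL}, and of the configuration LP with weights \cite{BFH}.

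The closest earlier work is by Viswanathan \cite{Vis}, who gave a randomized $(e^{1/e}-c_0)$-approximation for additive utilities. The constant $c_0>0$ is left unspecified in his theorem, and comes from a stability analysis with parameter $10^{-10}$. For SPLC utilities we know of no factor below $e^{1/e}$.

\subsection{Problem Formulation}

There are $n$ agents and $m$ item types, and type $i$ has $k_i$ copies. The input lists the marginal utilities $u_{ai1}\ge\dots\ge u_{aik_i}\ge0$ of each agent $a$ for each type $i$. We call $s=(a,i,j)$ a \emph{slot} of agent $a$ and type $i$, and write $u(S)=\sum_{s\in S}u_s$.

An \emph{allocation} gives each agent a set $S_a$ of her slots, using at most $k_i$ slots of type $i$ in total. If she receives one copy per slot, her true utility is at least $u(S_a)$, with equality when she holds the first slots of each type. So the optimal NSW is
\[
\OPT=\max\Big(\prod_a u(S_a)\Big)^{1/n}.
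\]
We assume $\OPT>0$. Additive utilities are the case where every $k_i=1$.

\subsection{Contributions}

\begin{theorem}\label{thm:main}
For SPLC utilities, the algorithm in Figure~\ref{fig:alg} runs in deterministic polynomial time and returns an allocation whose NSW is at least $\OPT/\sqrt2$.
\end{theorem}

The guarantee is proved against a relaxation that, for additive utilities, is the configuration LP of \cite{FL}. This gives a second result.

\begin{theorem}\label{thm:gap}
For additive utilities, the configuration LP for NSW has integrality gap at most $e^{0.3465}<\sqrt2$.
\end{theorem}

We do not determine the optimal factor. The best lower bound on this integrality gap is $2^{1/4}$ \cite{BFH}. The best hardness factors are $\sqrt{8/7}\approx1.069$ \cite{GHM} and, assuming the Unique Games Conjecture, $1.076$ \cite{Vis2}.

\subsection{Techniques}

Suppose an agent holds a $1-t$ fraction of very valuable items, together with many small items. Shmoys--Tardos rounding gives her the small items whether or not she gets a valuable one, and her expected log-utility drops by $t\ln(1/t)\le1/e$. This loss is concave in $t$, so it helps to randomize $t$ first and let the small items follow.

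This plan is due to Viswanathan \cite{Vis}, who builds on work on budgeted allocation \cite{KMN}. He partially rounds the large items by dependent rounding \cite{GKPS}, redistributes the small ones, and then applies \cite{ST}. We follow the same three steps. The following ideas make them effective for every instance.

\paragraph{Techniques Used in Building the Market.}
We describe the LP solution by spending, as in the convex programs of \cite{Shm,C+}. Each agent divides one dollar among her slots, and items are classified by their price. All agents therefore agree on which items are large.

Multiple copies cause a new difficulty. A copy released by one agent may be useless to all others, so that redistribution gains nothing. We add the constraint that the slot marginals of each type are the spectra of positive semidefinite matrices with sum at most the identity. The solution of Horn's problem shows that this constraint is polyhedral and tractable. It lets us analyze a type with many copies as if it were a single item.

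\paragraph{Techniques Used in Rounding.}
We prove a guarantee for Shmoys--Tardos rounding that is linear in spending and has one free parameter per agent. It reduces the analysis of each agent to a function of one variable. Dependent rounding may leave an agent almost where she started, so that she gains nothing. We pair each such agent with one who cannot move any further, and show that the second agent has enough slack for both.

\subsection{Overview of the Paper}

Section~\ref{sec:market} gives the relaxation, the prices and an upper bound on $\OPT$. Section~\ref{sec:round} describes the rounding algorithm. Section~\ref{sec:analysis} proves Theorems~\ref{thm:main} and~\ref{thm:gap}.

\section{The Market}\label{sec:market}

\subsection{Preliminaries}

Let $\cK_k$ be the set of arrays $x=(x_{aj})_{a\in[n],j\in[k]}$ with the following property. Each row is nonincreasing and nonnegative, and there are Hermitian $k\times k$ matrices $A_a$ with eigenvalues $x_{a1},\dots,x_{ak}$ and $\sum_aA_a\preceq\mathrm{Id}$.

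For a tuple $I=(I_a)$ of subsets of $[k]$, let $x(I)=\sum_a\sum_{j\in I_a}x_{aj}$. For a second tuple $J$, let $I_J$ be the tuple that keeps from each $I_a$ the elements whose ranks in $I_a$ lie in $J_a$. Unions and complements are taken agent by agent. We use Fulton's version of Klyachko's theorem \cite{Kly}.

\begin{theorem}[{\cite[Theorem 3 and Proposition 1]{Ful}}]\label{thm:horn}
For $1\le d\le k$ there are families $\cH(d,k)$ of $n$-tuples of $d$-subsets of $[k]$ such that:
\begin{enumerate}
\item An array $x$ with nonincreasing nonnegative rows lies in $\cK_k$ if and only if $x(I)\le d$ for all $d$ and all $I\in\cH(d,k)$.
\item Let $I\in\cH(d,k)$. If $J\in\cH(d',d)$, then $I_J\in\cH(d',k)$. If $J\in\cH(d',k-d)$, then $I\cup(I^c)_J\in\cH(d+d',k)$.
\end{enumerate}
\end{theorem}

We call the inequalities in part 1 \emph{Horn inequalities}. Knutson and Tao \cite{KT} show that the triples of spectra of Hermitian $k\times k$ matrices $A,B,A+B$ are the projection of an explicit polyhedral cone, given by $O(k^2)$ variables and constraints with coefficients $0,\pm1$. Applying this to the partial sums $A_1+\dots+A_a$ gives the following.

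\begin{fact}\label{fact:lp}
$\cK_k$ is the projection of an explicit polyhedron of size $\mathrm{poly}(n,k)$.
\end{fact}

\subsection{The Relaxation}

A \emph{configuration} of agent $a$ is a nonempty set $S$ of her positive-valued slots that contains an initial segment of each type. Writing $y_s=\sum_{S\ni s}y_{a,S}$, our relaxation is
\begin{equation}\label{eq:lp}
\begin{aligned}
\max\quad & L=\sum_{a,S}y_{a,S}\ln u(S)\\
\text{s.t.}\quad & \sum_Sy_{a,S}=1 \quad\forall a,\qquad (y_{aij})_{a,j}\in\cK_{k_i}\quad\forall i,\qquad y\ge0.
\end{aligned}
\end{equation}
An optimal allocation is feasible: let $A_a$ be the coordinate projection onto the copies that $a$ receives. When $k_i=1$, the constraint for type $i$ is just $\sum_ay_{ai1}\le1$.

\begin{lemma}\label{lem:solve}
A feasible solution of \eqref{eq:lp} with $L\ge n(\ln\OPT-10^{-5})$ can be found in polynomial time.
\end{lemma}
\begin{proof}
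Let $\epsilon=10^{-6}$. For each agent and each guess $U$ of her best slot value, discard the slots of larger value and round the rest down to multiples of $\epsilon U/\sum_ik_i$. A bundle with the correct guess loses at most an $\epsilon$ fraction of its value.

Configurations are then paths in a layered graph of polynomial size. A node records a type and the rounded value so far, and an arc chooses a number of copies. Let each agent send one unit of flow through the union of her graphs to end nodes of positive value. An end node earns the logarithm of its value, rounded down to a multiple of $\epsilon$. By Fact~\ref{fact:lp} this is an LP of polynomial size. Decompose an optimal flow into paths.
\end{proof}

\subsection{Spending and Prices}

Fix a feasible solution $y$. The \emph{share} of $s$ in $S$ is $w_{S,s}=u_s/u(S)$, and the \emph{spending} on $s$ is
\[
b_s=\sum_{S\ni s}y_{a,S}\,w_{S,s}\le y_s .
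\]
Each agent spends exactly one dollar, and $b_{aij}$ is nonincreasing in $j$. Slots with $b_s=0$ have $y_s=0$, and are ignored after the next lemma.

\begin{lemma}\label{lem:prices}
In polynomial time we can partition the slots of positive spending into \emph{markets} $M$, each within one type, with prices $p_M\in(0,1]$ and integer supplies $k_M$, so that the following hold. Write $p_s=p_M$ and $x_s=b_s/p_s$ for $s\in M$.
\begin{enumerate}
\item The supplies of the markets of type $i$ sum to at most $k_i$.
\item For each $M$ there are vectors $v_s\in\mathbb{C}^{k_M}$ with $\|v_s\|^2=x_s$ and $\sum_{s\in M}v_sv_s^*=\mathrm{Id}$, such that distinct slots of the same agent get orthogonal vectors. In particular $x_s\le1$ and $\sum_{s\in M}x_s=k_M$.
\item For every nonnegative nondecreasing function $g$, we have $\sum_sg(p_s)(y_s-x_s)\le0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a type with $k$ copies and nonzero spending array $b$. Since $b\le y$, Theorem~\ref{thm:horn} gives $b\in\cK_k$. Find by linear programming the least $p\le1$ with $x=b/p\in\cK_k$. Some Horn inequality $x(I)\le d$ is tight. Make the slots in $I$ a market with price $p$ and supply $d$.

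By part 2 of Theorem~\ref{thm:horn}, the restriction of $x$ to $I$ lies in $\cK_d$. Its entries sum to $d$, so the corresponding matrices sum to exactly $\mathrm{Id}$. Their scaled eigenvectors are the required $v_s$.

The restriction of $x$ to $I^c$ lies in $\cK_{k-d}$, because $x(I)+x((I^c)_J)\le d+d'$ for all $J\in\cH(d',k-d)$. Recurse on $I^c$ until no spending remains. The successive prices are nonincreasing.

By induction and part 2 again, the union of the first $r$ markets indexes a Horn inequality of $\cK_k$ whose right side is their total supply. So the sum of $y_s$ over this union is at most the sum of $x_s$. Summation by parts gives property 3.

It remains to find $I$. Let $D$ be a common denominator of $x$. The point $(1+1/(2kD))x$ has nonincreasing nonnegative rows, and violates exactly those Horn inequalities that are tight at $x$. The polytope $\cK_k$ is full-dimensional and we can optimize over it. Hence a violated facet can be found in polynomial time \cite[Section 6.5]{GLS}, and $I$ is its support.
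\end{proof}

The algorithm never needs the vectors $v_s$. They appear only in the analysis.

\subsection{Upper Bound on OPT}

Call a slot \emph{cheap} if $p_s\le0.73$ and \emph{expensive} otherwise. Let $q_a$ be the spending of $a$ on cheap slots. Define
\[
\gamma=\ln1.4,\qquad C(p)=p\ln\frac1p+\gamma(1-p),\qquad X(q)=\frac{e^{0.4q}-1}{0.4}.
\]
The last term of the next bound says that the LP loses value whenever an agent owns much more than a $q_a$ fraction of a cheap slot.

\begin{lemma}\label{lem:upper}
With $a$ denoting the agent of slot $s$,
\[
L\le\sum_sb_s\ln u_s+\sum_{s\text{ expensive}}x_sC(p_s)+\sum_{s\text{ cheap}}b_s\ln\frac1{p_s}-\frac27\sum_{s\text{ cheap}}b_s\big(x_s-X(q_a)\big)^+ .
\]
\end{lemma}
\begin{proof}
Let $\Phi=\sum_sb_s\ln(u_s/p_s)$, and write $w$ for $w_{S,s}$. Since $u(S)=u_s/w$, we have $\Phi-L=\sum_{a,S}y_{a,S}\sum_{s\in S}w\ln(w/p_s)$. Add property 3 of Lemma~\ref{lem:prices} with $g(p)=p+\gamma\mathbf 1[p>0.73]$. This gives
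\[
\Phi-L+\gamma\sum_{s\text{ exp.}}(x_s-b_s)\ \ge\ \sum_{a,S}y_{a,S}\Big[\sum_{s\in S}\Big(w\ln\frac w{p_s}-w+p_s\Big)+\gamma\sum_{s\in S\text{ exp.}}(1-w)\Big].
\]
For expensive $s$ we have $b_s\ln(1/p_s)+\gamma(x_s-b_s)=x_sC(p_s)$. So it suffices to show that the right side is at least $\frac27\sum_{s\text{ cheap}}b_s(x_s-X(q_a))^+$.

Fix any $\zeta_s\in[0,0.4]$ for the cheap slots. We use the elementary inequality
\[
w\ln(w/p)-w+p\ \ge\ w\ln(1+\zeta)-\zeta p\qquad(\zeta\ge0).
\]
If $S$ has only cheap slots, its bracket is at least $\sum_{s\in S}(w\ln(1+\zeta_s)-\zeta_sp_s)$. Such configurations have total probability at most $q_a$. If $S$ has an expensive slot, its bracket is at least $\gamma\sum_{s\in S\text{ cheap}}w\ge\sum_{s\in S\text{ cheap}}w\ln(1+\zeta_s)$. Hence the right side is at least
\[
\sum_{s\text{ cheap}}b_s\big(\ln(1+\zeta_s)-\zeta_sq_a/x_s\big).
\]
Take $\zeta_s=0$ if $x_s\le X(q_a)$, and $\zeta_s=0.4x_s$ otherwise. In the second case the expression in parentheses is $\ln(1+0.4x_s)-\ln(1+0.4X(q_a))$. This is at least $\frac27(x_s-X(q_a))$, because $x_s\le1$.
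\end{proof}

\section{Rounding the Market Solution}\label{sec:round}

\paragraph{High-level Idea of the Approach.}
Agents exchange the highest-priced items at random. Each agent keeps her total spending at one dollar by scaling her spending on low-priced items, whose prices then adjust. Items of intermediate price stay where they are. The resulting fractional allocation is rounded as in \cite{ST}.

\subsection{Pieces}

A \emph{piece} consists of a slot, a mass $\xi$ and a price $P$. Its spending is $\xi P$. Let $p_0=15/32$. We divide each slot into pieces, preserving both its mass $x_s$ and its spending $b_s$.
\begin{itemize}
\item If $p_s\le p_0$, the slot is one \emph{light} piece.
\item If $p_0<p_s\le0.73$, write $p_s=\theta p_0+(1-\theta)\,0.73$. The slot is \emph{split} into a light piece of mass $\theta x_s$ and price $p_0$, and a \emph{fixed} piece of mass $(1-\theta)x_s$ and price $0.73$.
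\item If $0.73<p_s\le0.96$, the slot is one fixed piece.
\item If $p_s>0.96$, the slot is one \emph{heavy} piece.
\end{itemize}
Thus in a cheap market $M$, all light pieces have the same price $\pi_M=\min(p_M,p_0)$ and take the same fraction $\theta_M$ of their slots.

Let $\nu(P)=1-3.1(P-0.73)$. For agent $a$, let $\ell_a$ be her light spending, and let $\mu_a=\sum\xi\,\nu(P)$, summed over her fixed pieces. Call her \emph{flexible} if
\[
0.2(1-\mu_a)<\ell_a<0.57(1-\mu_a),
\]
and \emph{rigid} otherwise. A flexible agent has $\mu_a<1$. We set $t_a=\ell_a/(1-\mu_a)$ and read off $\alpha_a,\beta_a$ from a block of Table~\ref{tab} whose interval contains $t_a$. In every block,
\begin{equation}\label{eq:range}
\beta_a\le0.6,\qquad\alpha_a\beta_a\le0.516,\qquad t_a(1-\alpha_a)\ge0.053 .
\end{equation}
For rigid agents we set $\alpha_a=\beta_a=0$.

\subsection{Exchanging Heavy Items}

Take a variable $B_s\in[0,p_s]$ for each heavy slot, and a variable $\delta_a\in[-\alpha_a\ell_a,\beta_a\ell_a]$ for each agent. Impose
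\begin{equation}\label{eq:flow}
\sum_{s\in M}B_s=p_Mk_M\quad\text{for each heavy market }M,\qquad
\delta_a+\sum_{s\text{ heavy of }a}(B_s-b_s)=0\quad\text{for each }a.
\end{equation}
View the variables as edges of a bipartite multigraph. The edge $B_s$ joins the agent of $s$ to its market, and $\delta_a$ joins $a$ to a common root. An edge is \emph{free} if its value lies strictly between its bounds.

\begin{lemma}\label{lem:exchange}
In polynomial time we can compute a distribution over solutions of \eqref{eq:flow} such that
\[
\Ex B_s=b_s,\qquad\Ex\delta_a=0,\qquad\Ex[\delta_a\delta_{a'}]\le0\quad(a\ne a'),
\]
and in every outcome the free edges form a forest.
\end{lemma}
\begin{proof}
We use dependent rounding \cite{GKPS}, starting from $B=b$ and $\delta=0$. Given a cycle of free edges, alternately add and subtract the same amount along it until an edge reaches a bound. Choose between the two directions at random so that the expected change is zero. This preserves \eqref{eq:flow}. At most two of the $\delta_a$ change, and they move in opposite directions, so $\Ex[\delta_a\delta_{a'}]$ does not increase.

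Apply one such step to every outcome that still has a free cycle. Then replace the probabilities by a basic feasible solution of the displayed moment conditions, which keeps the support polynomial. All coordinates retain their initial common denominator. The number of rounds is at most the number of edges.
\end{proof}

\subsection{Redistributing Light Items}

Fix an outcome. Let $Z_a=\delta_a/\ell_a$ for flexible agents and $Z_a=0$ for rigid ones. Let $Y_a=1+Z_a\in(0,1.6]$, and write $Y_s,Z_s$ for the values at the agent of $s$. We update the pieces as follows.
\begin{itemize}
\item A heavy piece keeps its price and gets mass $B_s/p_s$.
\item A fixed piece is unchanged.
\item In a cheap market $M$, choose $\Lambda\in(0,1.6]$ so that the numbers $x'_s=\min(1,x_sY_s/\Lambda)$ sum to $k_M$. This is possible because $M$ has at least $k_M$ slots and the sum is at most $k_M$ at $\Lambda=1.6$. The light piece of $s$ gets mass $\theta_Mx'_s$ and price $P_s=\pi_Mx_sY_s/x'_s$.
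\end{itemize}
The spending of each light piece is multiplied by $Y_s$, so each agent still spends one dollar. Each slot has total mass at most 1, and each market has total mass $k_M$. Every light price satisfies $P_s\le1.6p_0=3/4$.

Define $h(Y)=Y\ln Y-Y+1$. Let $\rho(Y)=h(Y)-(Y-1)^2/2$ for $Y\le1$, and $\rho(Y)=0$ for $Y\ge1$. Then $\rho$ is convex, and $h(Y)\le(Y-1)^2/2+\rho(Y)$ for all $Y>0$. The next lemma bounds the cost of the price changes.

\begin{lemma}\label{lem:contention}
For each cheap market $M$,
\[
\Ex\sum_{s\in M}x_sY_s\ln\frac{P_s}{\pi_M}\ \le\ \sum_{s\in M}x_s\,\Ex\Big[\frac{x_sZ_s^2}2+\rho(Y_s)\Big].
\]
\end{lemma}
\begin{proof}
By the KKT conditions, $x'$ maximizes $\sum_sx_sY_s\ln x'_s$ subject to $x'_s\le1$ and $\sum_sx'_s\le k_M$. Let $A=\sum_sY_sv_sv_s^*\succ0$. The numbers $x''_s=Y_sv_s^*A^{-1}v_s$ are at most 1 and sum to $k_M$. Jensen's inequality in an eigenbasis of $A$ gives $\ln(x_sY_s/x''_s)\le v_s^*(\ln A)v_s/x_s$. Therefore
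\[
\sum_sx_sY_s\ln\frac{x_sY_s}{x'_s}\ \le\ \tr(A\ln A)\ \le\ \tr(A-\mathrm{Id})+\tfrac12\tr\big((A-\mathrm{Id})^2\big)+\tr\rho(A).
\]
The first term has mean zero. For the second,
\[
\Ex\tr\big((A-\mathrm{Id})^2\big)=\sum_{s,s'}|v_s^*v_{s'}|^2\,\Ex[Z_sZ_{s'}]\le\sum_sx_s^2\,\Ex Z_s^2 ,
\]
since distinct slots of one agent are orthogonal and distinct agents are nonpositively correlated. For the third, a unit eigenvector $v$ of $A$ has eigenvalue $\sum_sY_s|v^*v_s|^2$, and the weights $|v^*v_s|^2$ sum to 1. Convexity of $\rho$ now gives $\tr\rho(A)\le\sum_sx_s\rho(Y_s)$.
\end{proof}

\subsection{Obtaining an Integral Allocation}

Let $z_s$ be the total mass of the pieces of $s$ after the update. Sort each agent's slots by nonincreasing value. Require that the number of slots she receives from each prefix be the total $z$-mass of that prefix, rounded up or down. Also require that each slot be used at most once, and each type $i$ at most $k_i$ times.

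These constraints come from two laminar families, so they are totally unimodular. We can therefore write $z$, in polynomial time, as a convex combination of allocations that satisfy them. This is the rounding of \cite{ST,FL}. Let $H(P)=-P\ln P-(1-P)\ln(1-P)$.

\begin{lemma}\label{lem:st}
Fix an agent and any $\lambda\in(0,0.58]$. Her random bundle $S$ satisfies
\[
\Ex\ln u(S)\ \ge\ \sum_{\text{light}}\xi P\Big(\ln\frac{u_s}P+1+\ln\lambda\Big)+\sum_{\text{fixed, heavy}}\xi\big(P\ln u_s+\min(H(P),\lambda)\big)-\lambda ,
\]
where the sums are over her updated pieces.
\end{lemma}
\begin{proof}
Let $U_j$ be the value of the slot at which her prefix mass first reaches $j$, or 0 if there is no such slot. Her total mass is at least her spending, which is 1, so $R=\sum_{j\ge1}U_j>0$. By the prefix constraints, the $j$-th best slot of $S$ has value at least $U_j$, and for $j\ge2$ at most $U_{j-1}$. Hence $u(S)\ge R$, and $S$ without its best slot has value at most $R$. Define
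\[
\varphi(r)=\min\{\ln(1+r),\varphi_0(r)\},\qquad
\varphi_0(r)=\begin{cases}\lambda r&\text{if }r\le1,\\ \lambda+\ln r&\text{if }r\ge1.\end{cases}
\]
We claim that every outcome satisfies
\begin{equation}\label{eq:bundle}
\ln\frac{u(S)}R\ \ge\ \sum_{s\in S}\varphi\Big(\frac{u_s}R\Big)-\lambda .
\end{equation}
Let the best slot have value $rR$ and the others have total value $r'R$, so that $(1-r)^+\le r'\le1$. The others contribute at most $\lambda r'$ to the sum. The function $\ln(r+r')-\lambda r'$ is concave in $r'$. At the two ends of the range it equals $\varphi_0(r)-\lambda$ and $\ln(1+r)-\lambda$. This proves \eqref{eq:bundle}.

Next we bound $\varphi$ from below, for $r>0$ and $P\in(0,1]$. Weighted AM--GM gives $\ln(1+r)\ge P\ln r+H(P)$. Using $v\ge1+\ln v$ separately for $r\le1$ and $r\ge1$ gives
\[
\varphi_0(r)\ge P\Big(\ln\frac rP+1+\ln\lambda\Big),\qquad\text{and}\qquad\varphi_0(r)\ge P\ln r+\lambda\quad\text{if }P\ge\lambda .
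\]
Fixed and heavy pieces have $P\ge\lambda$, so for them $\varphi(r)\ge P\ln r+\min(H(P),\lambda)$.

Light pieces have $P\le3/4$. The function $H(P)/P+\ln P$ is decreasing, and at $3/4$ it exceeds $0.462>1+\ln0.58$. So for them $\varphi(r)\ge P(\ln(r/P)+1+\ln\lambda)$.

Take expectations in \eqref{eq:bundle} and apply these bounds piece by piece. The terms in $\ln R$ cancel because $\sum\xi P=1$.
\end{proof}

\begin{figure}[ht]
\centering
\fbox{\begin{minipage}{0.92\textwidth}
\textbf{Input:} Marginal utilities $u_{aij}$. \qquad \textbf{Output:} An allocation.
\begin{enumerate}
\item Solve \eqref{eq:lp} as in Lemma~\ref{lem:solve}, and compute markets and prices as in Lemma~\ref{lem:prices}.
\item Divide the slots into pieces and compute $\alpha_a,\beta_a$ for each agent.
\item Compute the distribution of Lemma~\ref{lem:exchange}.
\item For each outcome, update the pieces and decompose $z$ into allocations.
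\item Return the allocation with the largest product of utilities among those found.
\end{enumerate}
\end{minipage}}
\caption{The $\sqrt2$-Approximation Algorithm.}\label{fig:alg}
\end{figure}

\paragraph{Running Time.}
After the LP is solved, all computations are exact and involve rationals of polynomial length. Steps 3 and 4 produce distributions of polynomial support. So the algorithm is deterministic and runs in polynomial time.

\section{Approximation Guarantee}\label{sec:analysis}

Throughout this section $c=0.3465$ and $\eta=0.024$, so $c-\eta=0.3225$. We show that the allocations of Step 4 satisfy $\Ex\sum_a\ln u(S_a)\ge L-cn$.

\subsection{Preliminaries}

\begin{fact}\label{fact:num}
For $P\in[0.73,0.96]$ we have $0<\nu(P)\le1$ and
\[
0.58\,\nu(P)\le H(P),\qquad C(P)\le(c-\eta)\nu(P),\qquad C(P)\le c\,\nu(P)-\frac{P-\nu(P)}{15}.
\]
For $P\in[0.96,1]$ we have $C(P)\le\min(H(P),0.053)$.
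\end{fact}
\begin{proof}
Both $H$ and $C$ are concave, and $\nu(0.96)=0.287$. The first inequality holds at both endpoints, since $H(0.73)>0.583$ and $H(0.96)>0.1679$.

For the second, use the tangent to $C$ at $0.73$. We have $C(0.73)<0.3206$ and $C'(0.73)<-1.02$, while the right side has value $0.3225$ and slope greater than $-1$.

For the third, use the tangent at $0.96$. We have $C(0.96)<0.0527$ and $C'(0.96)>-1.30$, while the right side has value greater than $0.0545$ and slope less than $-1.34$.

On $[0.96,1]$ the function $C$ is decreasing, and $H(P)-C(P)=(1-P)(\ln\frac1{1-P}-\gamma)\ge0$.
\end{proof}

For $t\in[0.2,0.57]$, with $Y=1+Z$ and $\lambda=\min(tY,0.58)$, define
\[
\hat x(t)=\frac{35X(t)+0.848}{36},\qquad
f_t(Z)=\lambda-tY(1+\ln\lambda)+t\Big(\rho(Y)+\frac{\hat x(t)Z^2}2\Big).
\]
This will be the loss of a flexible agent, apart from her fixed pieces. The next lemma says that, up to a linear term, she is under budget by $\eta$ at the ends of her range and over budget by at most $\eta$ elsewhere.

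\begin{lemma}\label{lem:one}
Let $\alpha,\beta$ come from a block of Table~\ref{tab} containing $t$. There is a number $\chi$ such that
\[
f_t(Z)-\chi Z\le
\begin{cases}
c-\eta&\text{for }Z\in\{-\alpha,\beta\},\\
c+\eta&\text{for }Z\in[-\alpha,\beta],\\
t\ln(1/t)&\text{for }Z\in[0,\beta].
\end{cases}
\]
\end{lemma}

\begin{table}[ht]
\centering
\begin{tabular}{ccc|cc|cccc}
$\alpha$&$\beta$&$\omega$&$t$&$\hat x(t)\approx$&$\kappa$&$\sigma$&$N$&$\tau$\\\hline
0.73&0.6&0.26&0.20&0.22599&0.0774&0.0222&0.0070&0\\
&&&0.28&0.31161&0.0963&0.0268&0.0347&0.014\\\hline
0.81&0.6&0.32&0.28&0.31161&0.0963&0.0268&0.0366&0.017\\
&&&0.34&0.37764&0.1058&0.0285&0.0450&0.028\\\hline
0.84&0.6&$1/e$&0.34&0.37764&0.1058&0.0285&0.0454&0.029\\
&&&0.39&0.43390&0.1103&0.0271&0.0454&0.031\\\hline
0.86&0.6&0.41&0.39&0.43390&0.1103&0.0271&0.0453&0.031\\
&&&0.46&0.51457&0.1116&0.0079&0.0377&0.050\\\hline
0.88&0.45&0.49&0.46&0.51457&0.1116&0.0106&0.0357&0.056\\
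&&&0.57&0.64599&0.1008&$-0.0330$&0.0042&0.083\\\hline
\end{tabular}
\caption{Each block covers the interval between its two values of $t$. The algorithm uses only $\alpha$ and $\beta$.}\label{tab}
\end{table}

\begin{proof}
Let $V=t\ln(1/t)$ and $\hat x=\hat x(t)$. Let $E(v)=0.58\,h(v/0.58)$ for $v\ge0.58$, and $E(v)=0$ otherwise. Expanding the definition gives $f_t(Z)=V+(V-t)Z-G(Z)$, where
\[
G(Z)=\begin{cases}
\frac12t(1-\hat x)Z^2&\text{if }Z\le0,\\[2pt]
t\big(h(Y)-\frac12\hat xZ^2\big)-E(tY)&\text{if }Z\ge0.
\end{cases}
\]
We claim that there are numbers $\kappa>0$, $\sigma$, $N\ge0$ and $\tau\ge0$ with
\begin{gather}
\kappa\le\tfrac12t(1-\hat x),\qquad\sigma\le G(\beta),\qquad N\ge\omega-t(1+\ln\omega)-(c-\eta),\label{eq:t1}\\
\sigma+\tau\beta\ge N,\qquad\kappa\alpha^2-\tau\alpha\ge N,\qquad N+\frac{\tau^2}{4\kappa}\le2\eta.\label{eq:t2}
\end{gather}
At the endpoints of each block, Table~\ref{tab} lists such numbers, as direct substitution shows. Inside a block, interpolate them linearly. Conditions \eqref{eq:t2} are convex, so they persist. Conditions \eqref{eq:t1} persist because $t\hat x(t)$ and $E$ are convex, which makes $t(1-\hat x)$ and $G(\beta)$ concave in $t$.

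Take $\chi=V-t+\tau$, so that $f_t(Z)-\chi Z=V-(G(Z)+\tau Z)$. Since $V\le\omega-t(1+\ln\omega)$, we have $V\le c-\eta+N$. The first two conditions in \eqref{eq:t2} now give the bound at $\beta$ and at $-\alpha$. The third gives the bound $c+\eta$ for $Z\le0$.

On $[0,\beta]$ the function $G(Z)+\tau Z$ is continuously differentiable. Its second derivative is $t(1/Y-\hat x)$ while $tY<0.58$, and $-t\hat x$ afterwards. So it is first convex and then concave. It starts at 0 with slope $\tau\ge0$ and ends at a value of at least $N\ge0$, so it is nonnegative throughout. This gives the bound $V$, and $V\le1/e<c+\eta$.
\end{proof}

\subsection{Main Proof}

\paragraph{The Loss of an Agent.}
We apply Lemma~\ref{lem:st} with the following parameters. A flexible agent uses $\lambda_a=\min(t_aY_a,0.58)$. A rigid agent uses $\lambda_a=0.57$ if $\ell_a\ge0.57(1-\mu_a)$, and $\lambda_a=0.2$ otherwise. By \eqref{eq:range}, we always have $0.053\le\lambda_a\le0.58$.

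Charge each fixed piece $(c-\eta)\xi$ if it comes from a split slot, and $C(P)\xi$ otherwise. Let $F_a$ be the total charge of agent $a$, and let $d_a$ be her spending on fixed pieces. By Fact~\ref{fact:num} and $\nu(0.73)=1$,
\begin{equation}\label{eq:F}
F_a\le(c-\eta)\mu_a,\qquad F_a\le c\mu_a-\frac{d_a-\mu_a}{15}.
\end{equation}
Define
\[
T_a=\begin{cases}
(1-\mu_a)f_{t_a}(Z_a)+F_a&\text{if $a$ is flexible},\\
\lambda_a(1-\mu_a)-\ell_a(1+\ln\lambda_a)+F_a&\text{if $a$ is rigid}.
\end{cases}
\]

\begin{lemma}\label{lem:loss}
$\Ex\sum_a\ln u(S_a)\ge L-\Ex\sum_aT_a$.
\end{lemma}
\begin{proof}
Sum Lemma~\ref{lem:st} over the agents, take the expectation over the outcomes of Lemma~\ref{lem:exchange}, and compare with Lemma~\ref{lem:upper}. The expected spending on each slot is $b_s$, so the terms in $\ln u_s$ agree. We account for the remaining terms by kind of piece.

A heavy piece has expected mass $x_s$, and $\min(H(p_s),\lambda_a)\ge C(p_s)$ by Fact~\ref{fact:num}. This covers its term in Lemma~\ref{lem:upper}.

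A fixed piece has $\min(H(P),\lambda_a)\ge\nu(P)\lambda_a$. So together the fixed pieces reduce the term $\lambda_a$ to $\lambda_a(1-\mu_a)$. An expensive fixed piece has the term $C(P)\xi$ in Lemma~\ref{lem:upper}, which is its charge.

Let $b'_s=\theta_Mx_s\pi_M$ be the initial spending of the light piece of $s\in M$. By Lemma~\ref{lem:contention}, apart from the terms in $\ln u_s$, the light pieces contribute at least
\[
\sum_a\Ex\big[\ell_aY_a(1+\ln\lambda_a)\big]+\sum_{s\text{ cheap}}b'_s\Big(\ln\frac1{\pi_M}-\Ex\Big[\frac{x_sZ_s^2}2+\rho(Y_s)\Big]\Big).
\]
For an unsplit slot, $b'_s\ln(1/\pi_M)=b_s\ln(1/p_s)$. For a split slot whose fixed piece has mass $\xi$, the tangent to $p\ln(1/p)$ at $p_0$ gives
\[
b_s\ln\frac1{p_s}-b'_s\ln\frac1{p_0}\ \le\ \xi\Big(0.73\ln\frac1{p_0}-0.73+p_0\Big)\ \le\ 0.2919\,\xi .
\]

It remains to bound $\sum_sb'_sx_s\,\Ex Z_a^2/2$ for a flexible agent $a$. We drop the subscript $a$. Since $Z\in[-\alpha,\beta]$ has mean zero, $\Ex Z^2/2\le\alpha\beta/2\le0.258<2/7$. Hence the last term of Lemma~\ref{lem:upper} pays for replacing each $x_s$ by $X(q)$, and we are left with $\ell X(q)\,\Ex Z^2/2$.

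Let $\mu'\le\mu$ be the total mass of her fixed pieces that come from split slots. Then $q=\ell+0.73\mu'\le(1-\mu')t+0.73\mu'$. Since $X$ is increasing and convex, and $X(0.73)<0.848$,
\[
\ell X(q)\le(1-\mu)tX(t)+(1-\mu)\mu'\cdot t\big(0.848-X(t)\big).
\]
We have $(1-\mu)\mu'\le\frac1{36}(1-\mu)+\frac{25}{36}\mu'$. This is clear if $\mu'\le\frac1{36}$. Otherwise it follows from $(1-\mu)(\mu'-\frac1{36})\le(1-\mu')(\mu'-\frac1{36})\le\frac{25}{36}\mu'$. Also $0\le t(0.848-X(t))\le t(0.848-t-0.2t^2)\le0.167$. Therefore
\[
\ell X(q)\,\frac{\Ex Z^2}2\ \le\ \ell\,\hat x(t)\,\frac{\Ex Z^2}2+\frac{25}{36}\cdot0.167\cdot0.258\,\mu'\ \le\ \ell\,\hat x(t)\,\frac{\Ex Z^2}2+0.03\,\mu' .
\]
Since $0.2919+0.03\le c-\eta$, the charges cover both costs of the split slots. As $\ell=(1-\mu)t$, the terms that remain are those of $T_a$.
\end{proof}

\paragraph{Pairing the Agents.}
For a flexible agent let $T'_a=T_a-(1-\mu_a)\chi_aZ_a$, with $\chi_a$ from Lemma~\ref{lem:one}. For a rigid agent let $T'_a=T_a$. Then $\Ex T'_a=\Ex T_a$.

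\begin{lemma}\label{lem:pair}
In every outcome of Lemma~\ref{lem:exchange}, $\sum_aT'_a\le cn$.
\end{lemma}
\begin{proof}
There are three kinds of agents.

\emph{Case 1: the edge $\delta_a$ is not free.} We show that $T'_a\le c-\eta$. For a flexible agent this follows from Lemma~\ref{lem:one} and \eqref{eq:F}. For a rigid agent, by \eqref{eq:F} it suffices to show that
\[
\lambda_a(1-\mu_a)-\ell_a(1+\ln\lambda_a)\le0.3225(1-\mu_a).
\]
If $\lambda_a=0.2$, then $0\le\ell_a\le0.2(1-\mu_a)$, and the left side is at most $0.2\ln5\,(1-\mu_a)\le0.3219(1-\mu_a)$. If $\lambda_a=0.57$ and $\mu_a\le1$, it is at most $0.57\ln(1/0.57)(1-\mu_a)\le0.3205(1-\mu_a)$. If $\mu_a>1$, it is at most $0.57(1-\mu_a)\le0.3225(1-\mu_a)$.

\emph{Case 2: $\delta_a$ is free and $a$ has a free heavy edge $B_s$.} Lemma~\ref{lem:one} and \eqref{eq:F} give $T'_a\le c+\eta$. The masses in the market of $s$ sum to an integer, so this market has a second free edge. That edge belongs to another agent $a'$, because the free edges form a forest.

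For the same reason, each component of free heavy edges contains at most one agent whose edge to the root is free. So $a'$ is in Case 1, and different agents of Case 2 get different partners. Each pair satisfies $T'_a+T'_{a'}\le2c$.

\emph{Case 3: $\delta_a$ is free and $a$ has no free heavy edge.} We show that $T'_a\le c$, dropping the subscript $a$. By \eqref{eq:range}, her spending on light and fixed pieces is
\[
\ell Y+d\ \ge\ 0.053(1-\mu)+0.73\mu\ >\ 0.04 .
\]
So she cannot also spend $p_s>0.96$ on a heavy slot, and all her heavy edges are zero. Thus $\ell Y+d=1$. Since $\ell+d\le1$, this forces $Z\ge0$. It also gives $d-\mu=(1-\mu)(1-tY)\ge(1-\mu)(1-1.6t)$. By the last bound of Lemma~\ref{lem:one} and the second bound of \eqref{eq:F},
\[
T'\ \le\ (1-\mu)\Big(t\ln\frac1t+\frac{1.6t-1}{15}\Big)+c\mu .
\]
The expression in large parentheses is at most $e^{-67/75}-1/15<0.343<c$.
\end{proof}

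\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:gap}]
By Lemmas~\ref{lem:loss} and~\ref{lem:pair}, some allocation found in Step 4 satisfies $\sum_a\ln u(S_a)\ge L-0.3465\,n$. This holds for every feasible solution of \eqref{eq:lp}, which proves Theorem~\ref{thm:gap}. For the solution of Lemma~\ref{lem:solve}, the returned allocation has NSW at least $e^{-0.34651}\,\OPT$. Since $\ln\sqrt2>0.34657$, Theorem~\ref{thm:main} follows.
\end{proof}

\end{document}
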